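\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Lcor}[Lthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb C}
\def\NN{\mathbb N}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\RR{\mathbb R}
\def\cO{\mathcal O}
\def\fm{\mathfrak m}
\def\eps{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}

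\title{Fano hypersurfaces with no nonlinear birational automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study birational maps of a Fano hypersurface by counting sections on infinitesimal neighborhoods of its birational models. For every smooth complex hypersurface $X$ of dimension $n$ and degree $d\ge (\frac12+o(1))n$, we prove that any birational map from $X$ to a smooth hypersurface is linear. In particular, $\Bir(X)$ is finite, and it is trivial when $X$ is general. We also show that $X$ has no rational fibration into uniruled varieties of small dimension.
\end{abstract}

\maketitle
\thispagestyle{empty}

Let $X\subset\PP^{n+1}_\CC$ be a smooth hypersurface of degree $d$ and dimension $n\ge3$. A basic question is whether the function field of $X$ remembers the embedding, so that every element of the birational automorphism group $\Bir(X)$ comes from $\PGL_{n+2}(\CC)$. If $d\ge n+2$, then $K_X$ is nef and the answer is yes. If $d\le n+1$, then $X$ is a Fano variety of index $r=n+2-d$, and the answer can be no. Every cubic has nonlinear birational involutions, and so do some quartics \cite{Kollar19}.

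The Noether--Fano method gives a positive answer for the two smallest values of the index. For $r=1$, work beginning with Iskovskikh--Manin \cite{IM} and completed by de Fernex \cite{deFernex} shows that $\Bir(X)=\Aut(X)$ for every smooth $X$ (see \cite{Kollar19} for the history). For $r=2$, Pukhlikov proved the same equality when $X$ is general and $n\ge14$ \cite[Cor.~1]{Pukhlikov}. He conjectured that his description of the rationally connected fibrations on $X$ extends to all smooth hypersurfaces of degree $d\ge\lfloor (n+5)/2\rfloor$ \cite[Conj.~1]{Pukhlikov}.

Hypersurfaces of higher index have been studied through Koll\'ar's degenerations to positive characteristic \cite{Kollar95}. Chen and Stapleton found Fano varieties of arbitrarily large index with trivial $\Bir$ in characteristic $p$, and they asked about finiteness over $\CC$ \cite{CS}. Chen, Ji, and Stapleton showed that $\Bir(X)$ is torsion-free for very general $X$ of degree $d\ge5\lceil(n+3)/6\rceil$, and they restricted the torsion in degrees down to about $2n/3$ \cite{CJS}. An element of infinite order can specialize to the identity, so their method leaves open whether these groups are trivial.

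We work in characteristic zero and make no generality assumption. Our main result covers asymptotically half of the Fano range.

\begin{Lthm}\label{thm:linear}
Let $X\subset\PP^{n+1}_\CC$ be any smooth hypersurface of dimension $n\ge3$ and degree
\begin{equation}\label{eq:range}\tag{$\star$}
d\ \ge\ \frac n2+1000\sqrt{n\log n}.
\end{equation}
Then every birational map from $X$ to a smooth hypersurface $X'\subset\PP^{n+1}_\CC$, of any degree, is the restriction of an element of $\PGL_{n+2}(\CC)$.
\end{Lthm}

\noindent When $d\ge n+2$, both canonical classes are nef. The map is then an isomorphism in codimension one, so it preserves the hyperplane class and is linear. Thus the content of Theorem~\ref{thm:linear} is the Fano case.

For $d\ge 3$, Matsumura and Monsky showed that the group of linear automorphisms of $X$ is finite, and that it is trivial for general $X$ \cite{MM}. This gives the following.

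\begin{Lcor}\label{cor:trivial}
If $X$ is a smooth hypersurface satisfying \eqref{eq:range}, then $\Bir(X)=\Aut(X)$ is finite. If in addition $X$ is general, then $\Bir(X)=\{1\}$.
\end{Lcor}

\noindent For $n\ge10^9$, every $d\ge 2n/3$ satisfies \eqref{eq:range}. So in large dimension $\Bir(X)$ is trivial for all of the very general hypersurfaces considered in \cite{CJS}. The table compares these results.

\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l|l}
degree & hypersurface & conclusion & reference\\ \hline
$d=n+1$ & smooth & $\Bir=\Aut$ & \cite{IM,deFernex}\\
$d=n\ge14$ & general & $\Bir=\{1\}$ & \cite{Pukhlikov}\\
$d\ge5\lceil(n+3)/6\rceil$ & very general & $\Bir$ is torsion-free & \cite{CJS}\\
$d\ge(\frac12+o(1))n$ & smooth & $\Bir=\Aut$ & Corollary~\ref{cor:trivial}
\end{tabular}
\end{center}

\medskip
The method also applies to fibrations. Koll\'ar showed that very general hypersurfaces of degree at least about $3n/4$ are not birational to conic bundles \cite{Kollar95}; see \cite{CCJS,Fiammengo} for refinements. We exclude uniruled fibers up to a dimension that grows linearly with $2d-n$.

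\begin{Lthm}\label{thm:fibrations}
Let $X$ be a smooth Fano hypersurface satisfying \eqref{eq:range}. If $X\dashrightarrow S$ is a dominant rational map with uniruled general fiber, then
\[
n-\dim S\ \ge\ \frac{2d-n-2}{3000}.
\]
In particular, $X$ is not ruled, and it is not birational to a conic bundle or to a del Pezzo fibration.
\end{Lthm}

\noindent It follows that $X$ is irrational. For an approach to irrationality through quantum cohomology, see \cite{CCKKM}.

Theorem~\ref{thm:linear} is deduced from an inequality that holds uniformly on all blowups of $X$. By a \emph{model} of $X$ we mean a morphism $\pi\colon W\to X$ that is a composition of blowups along smooth irreducible centers of codimension at least two. We write $H$ for the pullback of the hyperplane class.

\begin{Lthm}\label{thm:degree}
Let $X$ be a smooth Fano hypersurface satisfying \eqref{eq:range}, let $W$ be a model of $X$, and let $C$ be a free rational curve on $W$. Every big and base point free divisor $A$ on $W$ satisfies
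\[
H\cdot C\ \le\ \frac{5000\,n}{2d-n-2}\;A\cdot C.
\]
\end{Lthm}

\begin{remark}
We have not optimized the constants, and \eqref{eq:range} meets the Fano range only for $n$ larger than about $7\cdot10^7$. The slope $1/2$ is the limit of the method, which needs the degree to exceed the index. It is also the slope in Pukhlikov's conjecture. We do not prove that conjecture, which predicts $n-\dim S\ge d-1$ for rationally connected fibrations.
\end{remark}

\noindent\textbf{Notation.} From now on $X$ is a smooth Fano hypersurface of dimension $n\ge3$, degree $d$, and index $r$. We set
\[
t=d-r=2d-n-2,\qquad \eps=3000/t,\qquad \eta=\sqrt{n\log n}.
\]
In \S\S\ref{sec:thick}--\ref{sec:volume} we assume \eqref{eq:range}. Then $n\ge t\ge1999\,\eta$, which forces $\log n>17$ and $t^2>6\cdot10^7n$. On a model $W$ we put $\Lambda=K_W+2H$. The divisor $K_W+rH$ is linearly equivalent to an effective exceptional divisor. A rational curve is a nonconstant morphism from $\PP^1$, and it is \emph{free} if the pullback of the tangent bundle is nef. A general deformation of a free curve is free, passes through a general point, and avoids any given closed subset of codimension two \cite[II.3]{Kollar96}. We pass to such deformations without comment.

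\medskip
\noindent\textbf{Outline.} The proof follows the pattern of Diophantine approximation, in which auxiliary sections are played against a zero estimate. In \S\ref{sec:thick} we embed a model $W$ as a divisor with normal bundle $tH-K_W$. We then use extension of pluricanonical forms to bound the obstructions to lifting sections to its infinitesimal neighborhoods. In \S\ref{sec:jets} we prove two estimates for jets. The first produces many jets when volumes grow slowly. The second shows that sections on a thick enough neighborhood have few jets. In \S\ref{sec:volume} we conclude that the growth rate of a certain volume function avoids an interval, so by continuity it is always large. The theorems above are deduced in \S\ref{sec:applications}.

\section{Infinitesimal neighborhoods of birational models}\label{sec:thick}

A blowup of $X$ can be followed by blowups of $\PP^{n+1}$ in such a way that the sum of the normal class and the canonical class does not change.

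\begin{construction}\label{con:ambient}
Let $W_0$ be a smooth divisor in a smooth projective variety $Y_0$. Let $W_1\to W_0$ be the blowup of a smooth center $Z$ of codimension $c\ge2$, with exceptional divisor $E$. Blow up $Y_0$ along $Z$. The strict transform of $W_0$ is $W_1$, and its normal bundle is the pullback of the old one twisted by $-E$. Now blow up the ambient variety along $E\subset W_1$. This leaves $W_1$ unchanged and again twists its normal bundle by $-E$. After doing this $c-2$ times, the total twist is $-(c-1)E=-K_{W_1/W_0}$.

Let $\pi\colon W\to X$ be a model. Starting from $X\subset\PP^{n+1}$ and applying this procedure to each blowup, we obtain a smooth projective variety $Y\supset W$ and a birational morphism $\sigma\colon Y\to\PP^{n+1}$ extending $\pi$. The morphism $\sigma$ is an isomorphism at the generic point of $W$, and
\begin{equation}\label{eq:normal}
W|_W\ \sim\ dH-K_{W/X}\ \sim\ tH-K_W.
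\end{equation}
We write $iW\subset Y$ for the subscheme defined by $\cO_Y(-iW)$.
\end{construction}

\begin{lemma}\label{lem:ambient}
Let $W\subset Y$ be as above.
\begin{enumerate}
\item\label{item:split} Let $G$ be a divisor on $W$ and put $G_i=G+i(K_W-tH)$. Then $\cO_W(G)$ extends to a line bundle $L$ on $Y$ such that, for all $i\ge1$, the sequence of sheaves of vector spaces on $X$
\[
0\to\pi_*\cO_W(G_i)\to\pi_*(L|_{(i+1)W})\to\pi_*(L|_{iW})\to0
\]
is exact.
\item\label{item:curve} Let $C$ be a free rational curve through a general point of $W$, and put $m=H\cdot C$. Then $W\cdot C\le dm$, and $T_Y|_C\cong\bigoplus_{i=1}^{n+1}\cO(a_i)$ with
\[
0\le a_i\le2m\qquad\text{and}\qquad tm\le\textstyle\sum a_i\le(n+2)m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Pic(W)$ is generated by $H$ and the total transforms of the exceptional divisors. So we can take $L$ to be an integral combination of $\sigma^*\cO(1)$ and the total transforms of the exceptional divisors in Construction~\ref{con:ambient}. By \eqref{eq:normal}, only surjectivity needs proof, and this is local on $X$.

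Choose an affine open set $P^\circ\subset\PP^{n+1}$ on which $\cO(1)$ is trivial, $X$ has an equation $z$, and there is a vector field $\partial$ with $\partial z=1$. The vector field $\delta=z\partial$ vanishes along $X$. Hence it lifts to the blowup of any smooth center contained in $X$, and the lift preserves the ideal of the exceptional divisor. The lift vanishes along the strict transform of $X$, because it does so generically. By induction $\delta$ lifts to $\sigma^{-1}(P^\circ)$, and it preserves $L$ and every $L(-iW)$, viewed as sheaves of rational functions. It acts on $L(-iW)|_W=\cO_W(G_i)$ as multiplication by $i$, as one checks at the generic point of $W$.

Put $W^\circ=\pi^{-1}(X\cap P^\circ)$. The connecting map $H^0(iW^\circ,L)\to H^1(W^\circ,G_i)$ commutes with $\delta$. Its source is killed by $\prod_{0\le l<i}(\delta-l)$ and its target by $\delta-i$, so it is zero. This proves \eqref{item:split}.

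For \eqref{item:curve}, we have $0<-K_W\cdot C\le rm$. By \eqref{eq:normal}, $W\cdot C=tm-K_W\cdot C$ lies between $tm$ and $dm$, and $\sum a_i=tm-2K_W\cdot C$ lies between $tm$ and $(t+2r)m=(n+2)m$. The bundle $T_Y|_C$ is an extension of nef bundles, so $a_i\ge0$. Finally, $T_Y|_C$ is a subsheaf of the pullback of $T_{\PP^{n+1}}$, and $\Omega_{\PP^{n+1}}(2)$ is globally generated. Hence $a_i\le2m$.
\end{proof}

By part \eqref{item:split}, the obstructions to lifting sections lie in cohomology groups on $X$. We bound these by restricting to a hyperplane section. Part \eqref{item:extension} of the next lemma is a case of Varolin's extension theorem \cite{Varolin}. We include a proof, by the method of Siu \cite{Siu} and P\u aun \cite{Paun}.

\begin{lemma}\label{lem:h1}
Let $B$ be an ample divisor on a model $W$, let $p\ge1$ be an integer, and put $G=B+p\Lambda$.
\begin{enumerate}
\item\label{item:extension} If $D\in|H|$ is smooth, then $H^0(W,G)\to H^0(D,G|_D)$ is surjective.
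\item\label{item:h1} For all integers $a$ and $k\ge1$,
\[
h^1\big(X,\pi_*\cO_W(G-aH)\big)\ \le\ \frac{\max(a,0)}{k}\;h^0(W,G+kH).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following consequence of Nadel vanishing and the restriction theorem for multiplier ideals \cite[9.4.8, 9.5.1]{Laz}. Let $M$ be a divisor, and let $\Delta$ be an effective $\QQ$-divisor whose support does not contain $D$. If $M-K_W-D-\Delta$ is nef and big, then every section of $\cO_D(M)\otimes\mathcal J(D,\Delta|_D)$ extends to a section of $\cO_W(M)$.

Fix a nonzero $s\in H^0(D,G|_D)$. Choose $A$ so ample that $H^0(W,A)\to H^0(D,A|_D)$ is surjective and $b\Lambda+A$ is base point free for $0\le b<p$. For $q=lp+b$ with $0\le b<p$, put
\[
M_q=lG+b\Lambda+A,\qquad \Sigma_q=s^l\cdot H^0\big(D,(b\Lambda+A)|_D\big)\subset H^0(D,M_q|_D).
\]
We claim that every element of $\Sigma_q$ extends to $W$. This holds for $q=0$. Assume it for $q$, and let $\Delta_q\sim_\QQ M_q$ be the average of the divisors of extensions of two general elements of $\Sigma_q$. By Bertini's theorem, $\mathcal J(D,\Delta_q|_D)=\cO_D(-l\dv s)$. The class of $M_{q+1}-K_W-D-\Delta_q$ is $H$ or $H+B$, so the claim holds for $q+1$.

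Now let $c=(p-1)/(pl)$. The multiplier ideal of $c\Delta_{lp}|_D$ contains $\cO_D(-\dv s)$, and
\[
G-K_W-D-c\Delta_{lp}\ \sim_\QQ\ H+\tfrac1pB-cA
\]
is ample for $l\gg0$. Thus $s$ extends, which proves \eqref{item:extension}.

For \eqref{item:h1}, put $\mathcal G=\pi_*\cO_W(G)$. Multiplication by the linear form defining $D$ embeds $\mathcal G(b-1)$ in $\mathcal G(b)$, with cokernel contained in $\pi_*\cO_D(G+bH)$. So the kernel of $H^1(\mathcal G(b-1))\to H^1(\mathcal G(b))$ has dimension at most that of the cokernel of
\[
H^0(W,G+bH)\to H^0\big(D,(G+bH)|_D\big).
\]
For $b\ge0$ this cokernel vanishes, by \eqref{item:extension} applied to $B+bH$. Serre vanishing then gives $H^1(\mathcal G(b))=0$ for $b\ge0$. For $b<0$ the cokernel has dimension at most $h^0(D,G|_D)$. Hence $h^1(\mathcal G(-a))\le a\,h^0(D,G|_D)$ for $a\ge0$. Using \eqref{item:extension} once more,
\[
k\,h^0(D,G|_D)\le\sum_{b=1}^kh^0\big(D,(G+bH)|_D\big)\le h^0(W,G+kH).\qedhere
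\]
\end{proof}

Let $G$ and $L$ be as in Lemma~\ref{lem:ambient}\eqref{item:split}, and fix $U\ge1$. For $0\le i<U$, a section of $L$ on $UW$ that vanishes on $iW$ has a leading term in $H^0(W,G_i)$. Let $V_i\subset H^0(W,G_i)$ be the space of these leading terms.

\begin{proposition}\label{prop:lifting}
Suppose that $G=B+p\Lambda+bH$, where $B$ is ample and $p,b\ge0$ are integers. Then for every integer $k\ge U$,
\[
\sum_{i=0}^{U-1}\codim V_i\ \le\ (t+2)\sum_{i=1}^{U-1}h^0\big(W,B+(p+i)\Lambda+kH\big).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ambient}\eqref{item:split},
\[
\sum_{i=0}^{U-1}\dim V_i=h^0(UW,L)\ge\sum_{i=0}^{U-1}h^0(W,G_i)-\sum_{i=1}^{U-1}h^1\big(X,\pi_*\cO_W(G_i)\big).
\]
We have $G_i=B+(p+i)\Lambda-aH$ with $a=i(t+2)-b\le k(t+2)$. Now apply Lemma~\ref{lem:h1}\eqref{item:h1}.
\end{proof}

\section{Jets at a general point}\label{sec:jets}

In this section we give a lower bound and an upper bound for the number of jets of a linear series. The lower bound holds on any smooth variety. It uses differentiation with respect to the base point, as in \cite{EKL}, and generic initial monomials, which are also used to study jets in \cite{FL}.

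\begin{lemma}\label{lem:manyjets}
Let $W$ be a smooth projective variety of dimension $n$, let $V\subset H^0(W,G)$ be a nonzero subspace, and let $N$ be a big and base point free divisor. Let $\kappa$ be a positive multiple of $64$, and suppose that
\[
h^0(W,G+q\kappa N)\le3\cdot2^q\dim V\qquad\text{for }q=1,\dots,n.
\]
Put $j_0=n\kappa/64$. Then for general $x\in W$, the image of $V$ in $\cO_W(G)\otimes\cO_W/\fm_x^{j_0+1}$ has dimension at least $\frac12\binom{n+j_0}{n}$.
\end{lemma}

\begin{proof}
Take $x$ in an open set on which the dimensions of the spaces $V\cap\fm_x^a$ are constant and the map given by $|N|$ is immersive. The lowest order forms at $x$ of the elements of $V$ span a graded space of polynomials, of dimension $\dim V$. This space is closed under differentiation. Indeed, a section vanishing to order $a$ at $x$ belongs to a holomorphic family $s_{x'}\in V\cap\fm_{x'}^a$, and we may differentiate this family in $x'$.

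Choose general linear coordinates $z_1,\dots,z_n$ on $T_xW$, and order monomials lexicographically with $z_n>\dots>z_1$. Assign to each nonzero section the exponent of the largest monomial in its lowest order form. Exponents add when sections are multiplied. Let $\Gamma\subset\NN^n$ be the set of exponents of elements of $V$. Then $|\Gamma|=\dim V$, and the dimension we want to bound is the number of $\alpha\in\Gamma$ with $|\alpha|\le j_0$.

By the first paragraph, $\Gamma$ is closed under lowering a positive coordinate. By Galligo's theorem \cite[Thms.~15.20, 15.23]{Eisenbud}, it is also closed under moving one unit from a coordinate to a later coordinate. Moving the surplus from left to right, we see that for $\beta\in\NN^n$,
\begin{equation}\label{eq:borel}
\alpha\in\Gamma\ \text{ and }\ \sum_{i\le l}\beta_i\le\sum_{i\le l}\alpha_i\ \text{ for all }l\quad\Longrightarrow\quad\beta\in\Gamma.
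\end{equation}

Let $T\subset\{1,\dots,n\}$ have $q$ elements, and let $\Gamma_T$ be the set of $\alpha\in\Gamma$ with $\alpha_i=0$ for all $i\in T$. The divisor $N$ has sections with lowest order forms $1,z_1,\dots,z_n$. So the exponents of $H^0(G+q\kappa N)$ include all $\alpha+\beta$, where $\alpha\in\Gamma_T$ and $\beta$ is supported on $T$ with entries less than $\kappa$. Therefore $\kappa^q|\Gamma_T|\le3\cdot2^q|\Gamma|$.

Call a coordinate \emph{small} if it is less than $\kappa/16$. The number of $\alpha\in\Gamma$ whose coordinates in $T$ are all small is at most $(\kappa/16)^q|\Gamma_T|\le3\cdot8^{-q}|\Gamma|$. There are at most $4^{q-1}$ subsets of size $q$ in $\{1,\dots,2q-1\}$, and $\sum_{q\ge1}4^{q-1}\cdot3\cdot8^{-q}<1$. So there is an $\alpha\in\Gamma$ which, for every $q$, has fewer than $q$ small coordinates of index at most $2q-1$. For every $l$, at least half of the first $l$ coordinates of $\alpha$ are then not small, and $\sum_{i\le l}\alpha_i\ge l\kappa/32$.

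Finally, choose $\beta\in\NN^n$ uniformly at random subject to $|\beta|\le j_0$. Its coordinates are exchangeable with mean at most $\kappa/64$, so the averages $\frac1l\sum_{i\le l}\beta_i$ form a reversed martingale. By Doob's maximal inequality, with probability at least $1/2$ all of these averages are at most $\kappa/32$. In that case $\beta\in\Gamma$ by \eqref{eq:borel}.
\end{proof}

We return to the divisor $W\subset Y$ of Construction~\ref{con:ambient}. Let $R(j)=\binom{n+1+j}{n+1}$ be the dimension of the space of $j$-jets at a point of $Y$. For a line bundle $L$ on $Y$, let $\rho(L,U,j)$ be the rank, at a general point $x\in W$, of the map
\[
H^0(UW,L)\to L\otimes\cO_{UW}/\fm_x^{j+1}.
\]

\begin{proposition}[Zero estimate]\label{prop:zero}
Let $C$ be a free rational curve on $W$ and put $m=H\cdot C$. Let $k$ be sufficiently large in terms of $n$ and $d$, and suppose that
\[
L\cdot C\le6km,\qquad U=\Big\lceil\frac{\eps k\log n}{20}\Big\rceil,\qquad \frac{n\eps k}{64}\le j\le\frac{(n+1)\eps k}{64}.
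\]
Then $\rho(L,U,j)<R(j)/n^2$.
\end{proposition}

\begin{proof}
Write $\rho=\rho(L,U,j)$, and note that $U\le j$ and $U\le k$. We may assume that $C$ passes through a general point. Let $a_1,\dots,a_{n+1}$ be as in Lemma~\ref{lem:ambient}\eqref{item:curve}, and put $w(\alpha)=\sum a_i\alpha_i$ for $\alpha\in\NN^{n+1}$.

Let $\mathcal P$ be the pullback to $C$ of the bundle of principal parts of $L$ of order $j$ on $Y$. It is filtered by the bundles $\mathrm{Sym}^a\Omega_Y\otimes L$ with $a\le j$. Hence it has a filtration by line bundles of degrees $L\cdot C-w(\alpha)$, one for each $\alpha$ with $|\alpha|\le j$. Since $W$ is smooth, multiplication by the equation of $UW$ identifies the principal parts of $L(-UW)$ of order $j-U$ with a subbundle $\mathcal Z\subset\mathcal P$. This subbundle has rank $R(j-U)$ and slope
\[
L\cdot C-U\,(W\cdot C)-\frac{j-U}{n+2}\sum a_i\ \ge\ L\cdot C-(Ud+j)m\ \ge\ L\cdot C-2nkm.
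\]

The fiber of $\mathcal P/\mathcal Z$ at $x$ is $L\otimes\cO_{UW}/\fm_x^{j+1}$. So $H^0(UW,L)$ generates a subsheaf of $\mathcal P/\mathcal Z$ of rank $\rho$ and nonnegative degree. Its preimage $\mathcal F\subset\mathcal P$ has rank $\rho+R(j-U)$, and $\deg\mathcal F\ge\deg\mathcal Z$. Intersecting $\mathcal F$ with the filtration gives a set $\Sigma$ of $\rho+R(j-U)$ distinct exponents with $\deg\mathcal F\le\sum_{\alpha\in\Sigma}(L\cdot C-w(\alpha))$. Comparing the two bounds,
\begin{equation}\label{eq:wronskian}
\sum_{\alpha\in\Sigma}w(\alpha)\ \le\ 6km\,\rho+2nkm\,R(j-U).
\end{equation}

We need two counts. First, $(n+1)U/j\ge3.2\log n$, so for large $k$
\begin{equation}\label{eq:tail}
\frac{R(j-U)}{R(j)}\le\exp\Big(-\frac{(n+1)U}{j+n+1}\Big)\le\frac1{n^3}.
\end{equation}
Second, let $Q$ be the number of $\alpha$ with $|\alpha|\le j$ and $w(\alpha)\le24km$. Put $\theta=(n+1)/j$, which tends to $0$ as $k\to\infty$. Then
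\begin{align*}
Q&\le\sum_{\alpha\in\NN^{n+1}}\exp\Big(\theta(j-|\alpha|)+\theta\,\frac{24km-w(\alpha)}{2m}\Big)\\
&=(1+o(1))\,\Big(\frac e\theta\Big)^{n+1}e^{12k\theta}\prod_{i}\Big(1+\frac{a_i}{2m}\Big)^{-1}.
\end{align*}
By Stirling's bound, $(e/\theta)^{n+1}\le e(n+1)R(j)$. We also have $12k\theta\le780/\eps=0.26\,t$. Since $0\le a_i\le 2m$ and $1+x\ge2^x$ on $[0,1]$, the product is at most $2^{-t/2}$. Thus for large $k$
\begin{equation}\label{eq:light}
Q\le3n\,e^{-t/12}R(j)\le\frac{R(j)}{2n^2}.
\end{equation}

Suppose that $\rho\ge R(j)/n^2$. By \eqref{eq:light}, at least $\rho/2$ elements of $\Sigma$ have $w(\alpha)>24km$, so the left side of \eqref{eq:wronskian} is at least $12km\rho$. By \eqref{eq:tail}, the right side is at most $8km\rho$. This is a contradiction.
\end{proof}

\begin{remark}
The bound $a_i\le2m$ comes from the map to $\PP^{n+1}$. It forces the degree of $T_Y|_C$ to spread over at least $t/2$ summands, which gives the exponential saving in \eqref{eq:light}. The bound would fail if $Y$ were replaced by the total space of the normal bundle of $W$.
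\end{remark}

\section{Growth of adjoint volumes}\label{sec:volume}

Fix a model $W$ and a free rational curve $C$ on $W$. The obstruction spaces in Proposition~\ref{prop:lifting} involve larger multiples of $\Lambda$ than the sections we want to lift. The following definition lets us compare the two.

\begin{definition}
For a nef and big class $B\in N^1(W)_\RR$, put
\[
v(B)=\sup_{y\ge0}\ e^{-ny}\vol(B+y\Lambda).
\]
\end{definition}

\begin{lemma}\label{lem:v}
The function $v$ has the following properties.
\begin{enumerate}
\item\label{item:cont} The supremum is attained at some $y\in[0,1]$, and $v$ is positive and continuous.
\item\label{item:concave} The function $\log v$ is concave.
\item\label{item:scale} If $B'$ is nef and $\lambda\ge1$, then $v(B)\le v(B+B')$ and $v(\lambda B)\le\lambda^nv(B)$.
\item\label{item:H} For $c\ge1$ we have $v(cH)=c^nd$.
\end{enumerate}
\end{lemma}

\begin{proof}
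The volume is continuous and homogeneous of degree $n$, it does not decrease when a nef class is added, and its logarithm is concave on the big cone \cite[\S2.2.C, Thm.~11.4.9]{Laz}. For $y\ge1$ we have $\vol(B+y\Lambda)\le y^n\vol(B+\Lambda)$ and $y^ne^{-ny}\le e^{-n}$. This gives \eqref{item:cont}. Maximizing a concave function over one variable gives a concave function, so \eqref{item:concave} holds. Part \eqref{item:scale} follows from monotonicity and from $\vol(\lambda B+y\Lambda)=\lambda^n\vol(B+\frac y\lambda\Lambda)$. Finally, $\Lambda$ is the sum of $(2-r)H$ and an effective exceptional divisor. So $\vol(cH+y\Lambda)\le(c+y)^nd\le e^{ny}c^nd$, with equality at $y=0$.
\end{proof}

\begin{proposition}\label{prop:gap}
Let $B$ be an ample $\QQ$-divisor with $B\cdot C\le H\cdot C$, and suppose that
\[
v(B+2H)\ge e^{\eta/5}\,v(B+H).
\]
Then $v(B+2H+\eps N)\ge2\,v(B+2H)$ for every big and base point free divisor $N$.
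\end{proposition}

\begin{proof}
Suppose that the conclusion fails for some $N$. By concavity of $\log v$,
\begin{equation}\label{eq:slow}
v(B+2H+q\eps N)\le2^q\,v(B+2H)\qquad\text{for all }q\ge1.
\end{equation}
Choose a rational number $y\in[0,1]$ such that
\[
M=B+y\Lambda+2H\quad\text{satisfies}\quad\vol(M)\ge0.9\,\nu,\quad\text{where }\nu=e^{ny}v(B+2H).
\]
Let $k$ be large and divisible, so that $h^0(kM)\ge(0.9\,\nu-o(1))k^n/n!$. Put
\[
u=\frac{\eps\log n}{20},\quad U=\lceil uk\rceil,\quad I=\frac k{nd},\quad\kappa=\eps k,\quad j_0=\frac{n\kappa}{64},\quad j=j_0+I.
\]
Then $I\le U\le k$ and $I\le\kappa/64$. Let $L$ be the extension of $G=kM+\frac knH$ given by Lemma~\ref{lem:ambient}\eqref{item:split}. Since $K_W\cdot C<0$ and $y\le1$, we have $L\cdot C\le6k\,H\cdot C$. So Proposition~\ref{prop:zero} applies to $(L,U,j)$. We will contradict it.

\emph{Step 1: most sections lift to $UW$.} Uniformly for $0\le i<U$,
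\[
h^0\big(kB+(ky+i)\Lambda+kH\big)\le\big(e^{n(y+u)}v(B+H)+o(1)\big)\frac{k^n}{n!}.
\]
For a fixed value of $i/k$ this follows from the definition of $v$. It is uniform because changing $i$ by one changes the left side by $O(k^{n-1})$. Now $nu=150\,\eta^2/t\le0.08\,\eta$ and $0.12\,\eta\ge4\log n$, so our hypothesis gives $e^{n(y+u)}v(B+H)\le\nu/n^4$. By Proposition~\ref{prop:lifting}, the spaces $V_i$ of leading terms satisfy
\begin{equation}\label{eq:codim}
\sum_{i<U}\codim V_i\le(t+2)\,k\,\Big(\frac\nu{n^4}+o(1)\Big)\frac{k^n}{n!}\le\frac I4\,h^0(kM).
\end{equation}
For $0\le i<I$, the divisor
\[
G_i-kM=\Big(\frac kn-id\Big)H+i(K_W+rH)
\]
has a nonzero section $\tau_i$. Let $V_i'=\{s\in H^0(kM):\tau_is\in V_i\}$, so that $\codim V_i'\le\codim V_i$. By \eqref{eq:codim}, we have $\dim V_i'\ge\frac12h^0(kM)$ for at least $I/2$ indices $i<I$. Call these indices \emph{good}.

\emph{Step 2: the lifted sections have too many jets.} If $i$ is good and $1\le q\le n$, then \eqref{eq:slow} gives
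\[
h^0(kM+q\kappa N)\le(2^q\nu+o(1))\frac{k^n}{n!}\le3\cdot2^q\dim V_i'.
\]
By Lemma~\ref{lem:manyjets}, the $j_0$-jets of $V_i'$ at a general point $x\in W$ span a space of dimension at least $\frac12\binom{n+j_0}n$. The same holds for $V_i$, as $\tau_i(x)\ne0$.

Filter $L\otimes\cO_{UW}/\fm_x^{j+1}$ by the order of vanishing along $W$. The $i$-th graded piece is $\cO_W(G_i)\otimes\cO_W/\fm_x^{j-i+1}$. The $i$-th graded piece of the image of $H^0(UW,L)$ contains the image of $V_i$. Since $j-i\ge j_0$ for $i<I$, summing over the good indices gives $\rho(L,U,j)\ge I j_0^n/(4\,n!)$. Set
\[
\xi=\frac{(n+1)I}{j_0}=\frac{64(n+1)}{n^2d\eps}.
\]
Since $3000\le d\eps\le n+1$, we have $64/n^2\le\xi\le1$. Therefore, for large $k$,
\[
\frac{\rho(L,U,j)}{R(j)}\ge(1-o(1))\,\frac\xi4\Big(\frac{j_0}j\Big)^{n+1}\ge(1-o(1))\,\frac{\xi e^{-\xi}}4>\frac1{n^2}.
\]
This contradicts Proposition~\ref{prop:zero}.
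\end{proof}

For $N=H$, the conclusion of Proposition~\ref{prop:gap} is stronger than its hypothesis. This lets us remove the hypothesis by moving $B$ continuously to $0$.

\begin{theorem}\label{thm:growth}
Let $B\in N^1(W)_\RR$ be nef with $B\cdot C\le H\cdot C$. Then
\begin{enumerate}
\item\label{item:growthH} $v(B+2H)\ge2^{1/\eps}\,v(B+H)$, and
\item\label{item:growthN} $v(B+2H+\eps N)\ge2\,v(B+2H)$ for every big and base point free divisor $N$.
\end{enumerate}
\end{theorem}

\begin{proof}
The classes $B$ in the statement form a convex set $\mathcal K$. It contains $0$, and ample rational classes are dense in it because $H\cdot C>0$. Consider the continuous function
\[
g(B)=\log v(B+2H)-\log v(B+H)
\]
on $\mathcal K$. If $B\in\mathcal K$ is ample and rational and $g(B)\ge\eta/5$, then concavity and Proposition~\ref{prop:gap} give
\[
g(B)\ge\frac{\log v(B+(2+\eps)H)-\log v(B+2H)}{\eps}\ge\frac{\log2}\eps.
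\]
By density, $g$ takes no value in the open interval $(\eta/5,\ \eps^{-1}\log2)$. This interval is nonempty, since $\eps^{-1}\log2\ge0.46\,\eta$. By Lemma~\ref{lem:v}\eqref{item:H}, we have $g(0)=n\log2>\eta/5$. As $\mathcal K$ is connected, $g\ge\eps^{-1}\log2$ on all of $\mathcal K$. This is \eqref{item:growthH}. Proposition~\ref{prop:gap} now gives \eqref{item:growthN} for ample rational $B$, and the general case follows by continuity.
\end{proof}

\section{Applications to birational maps of Fano hypersurfaces}\label{sec:applications}

Theorems~\ref{thm:fibrations} and~\ref{thm:degree} follow by comparing Theorem~\ref{thm:growth} with the scaling property of $v$.

\begin{proof}[Proof of Theorem~\ref{thm:fibrations}]
We may take $S$ to be projective. By Hironaka's theorem, the map becomes a morphism on some model $W$. Let $A$ be the pullback of an ample divisor on $S$, and let $C$ be a free rational curve in a general fiber. The fiber has trivial normal bundle, so $C$ is free on $W$, and $A\cdot C=0$. For every $s>0$, Theorem~\ref{thm:growth}\eqref{item:growthH} and Lemma~\ref{lem:v}\eqref{item:scale} give
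\[
v(2sA+H)\le2^{-1/\eps}v(2sA+2H)\le2^{n-1/\eps}v(sA+H).
\]
Hence $v(sA+H)=O(s^{n-1/\eps})$ as $s\to\infty$. On the other hand, $v(sA+H)\ge(sA+H)^n$, which grows like $s^{\dim S}$. So $n-\dim S\ge1/\eps=t/3000$. This number is larger than $2$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Since $A$ is big and $C$ is free, $A\cdot C>0$. Put $s=(H\cdot C)/(A\cdot C)$, and apply Theorem~\ref{thm:growth}\eqref{item:growthN} with $B=sA$ and $N=A$. Together with Lemma~\ref{lem:v}\eqref{item:scale}, this gives
\[
2\,v(sA+2H)\le v\big((s+\eps)A+2H\big)\le(1+\eps/s)^n\,v(sA+2H).
\]
Therefore $s\le n\eps/\log2\le5000\,n/t$.
\end{proof}

A birational map $\phi\colon X\dashrightarrow X'$ of smooth hypersurfaces of dimension $n\ge3$ is given by forms $\phi_0,\dots,\phi_{n+1}$ of the same degree that have no common divisor on $X$. We call this number the \emph{degree} of $\phi$. Theorem~\ref{thm:degree} bounds the degree of $\phi^{-1}$, so it remains to treat maps of small degree. The next lemma does not need \eqref{eq:range}.

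\begin{lemma}\label{lem:lowdegree}
Let $\phi\colon X\dashrightarrow X'$ be a birational map between smooth Fano hypersurfaces of dimension $n\ge3$ and degrees $d$ and $d'$. Let $\mu$ and $\mu'$ be the degrees of $\phi$ and $\phi^{-1}$. If $\mu\le d-2$, then $(d-\mu)\mu'\le d'-1$.
\end{lemma}

\begin{proof}
Let $\pi\colon W\to X$ be a model on which $\phi$ becomes a morphism $\pi'\colon W\to X'$, and let $H'$ be the pullback of the hyperplane class of $X'$. The base ideal $\mathfrak b=(\phi_0,\dots,\phi_{n+1})\subset\cO_X$ satisfies $\mathfrak b\cO_W=\cO_W(-E)$, where $E\sim\mu H-H'$. A general free rational curve on $X'$ lies in the open set over which $\pi'$ is an isomorphism, so it lifts to a free curve $C$ on $W$. Writing $c=H'\cdot C>0$, we have
\begin{equation}\label{eq:degrees}
H\cdot C=\mu'c\qquad\text{and}\qquad E\cdot C=(\mu\mu'-1)c.
\end{equation}

Let $F$ and $F'$ be the equations of $X$ and $X'$. Then $F'(\phi)=FJ$ for some form $J$, possibly zero. Differentiating, we obtain
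\begin{equation}\label{eq:chain}
J\,\partial_iF=\sum_l(\partial_lF')(\phi)\,\partial_i\phi_l\qquad\text{on }X.
\end{equation}
Suppose first that $J|_X\ne0$. The partial derivatives of $F$ have no common zero, so \eqref{eq:chain} shows that $J$ lies locally in $\mathfrak b^{d'-1}$. Hence $(d'\mu-d)H-(d'-1)E$ is effective. Intersecting with $C$ and using \eqref{eq:degrees} gives $(d-\mu)\mu'\le d'-1$.

We now show that $J|_X=0$ is impossible. The Jacobian matrix of $(\phi_0,\dots,\phi_{n+1})$ induces a map $\pi^*T_{\PP^{n+1}}\to\pi'^*T_{\PP^{n+1}}(E)$. If $J|_X=0$, then by \eqref{eq:chain} its image lies in $\pi'^*T_{X'}(E)$. Along $C$ we have $\pi'^*T_{X'}=T_W$, which maps to $\pi^*T_X$. The composition
\[
\psi\colon\pi^*T_{\PP^{n+1}}|_C\to\pi^*T_X(E)|_C
\]
is generically the identity on $\pi^*T_X$. So $\mathrm{id}-\psi$ induces a nonzero map from the normal bundle $\cO_W(dH)|_C$ to $\pi^*T_{\PP^{n+1}}(E)|_C$. Since $\Omega_{\PP^{n+1}}(2)$ is globally generated, $(dH-E)\cdot C\le2H\cdot C$. By \eqref{eq:degrees} this says $(d-\mu-2)\mu'\le-1$, contrary to $\mu\le d-2$.
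\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By the comment after the theorem, we may assume that $X$ is Fano. Let $\phi\colon X\dashrightarrow X'$ be birational. Then $X'$ is uniruled, so it is Fano. Let $d'$, $\mu$, and $\mu'$ be as in Lemma~\ref{lem:lowdegree}.

Put $f=\min(d',n)$. Projection from a general $f$-plane fibers $X'$ in smooth hypersurfaces of dimension $f$ and degree $d'\le f+1$, and these are uniruled. So Theorem~\ref{thm:fibrations} gives $d'\ge f\ge t/3000$. In particular $d'\ge8$. Next, apply Theorem~\ref{thm:degree} to $A=H'$ and the curve $C$ in \eqref{eq:degrees}. Since $t^2>6\cdot10^7n$, we get
\[
\mu'\le\frac{5000\,n}t\le\frac t{6000}\le\frac{d'}2.
\]
Lemma~\ref{lem:lowdegree} for $\phi^{-1}$ gives $(d'-\mu')\mu<d$, so $\mu<2d/d'\le d/4$. The lemma then also applies to $\phi$, and gives $(d-\mu)\mu'<d'$. Multiplying these two inequalities, we find $\frac38\,\mu\mu'<1$. Hence $\mu=1$ or $\mu'=1$.

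So one of $\phi$ and $\phi^{-1}$ is given by linear forms. These forms are linearly independent, because neither hypersurface lies in a hyperplane. Thus $\phi$ is the restriction of an element of $\PGL_{n+2}(\CC)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trivial}]
Theorem~\ref{thm:linear} with $X'=X$ identifies $\Bir(X)$ with the group of linear automorphisms of $X$. By \cite{MM}, this group is finite, and it is trivial for general $X$.
\end{proof}

\end{document}
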